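\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ci}{\mathcal{I}}
\newcommand{\Co}{\mathcal{O}}
\newcommand{\Cg}{\mathcal{G}}
\newcommand{\Cp}{\mathcal{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ddiv}{\mathrm{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Effective adjunction]{Effective adjunction for log Calabi--Yau fibrations of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the effective $\mathbf{b}$-semiampleness conjecture of Prokhorov and Shokurov for log Calabi--Yau fibrations of bounded Iitaka volume, and for every fibration of a Calabi--Yau variety. The fibers may have any dimension, and they are not assumed to carry a polarization of bounded volume. We also show that the ample models of the moduli parts form a bounded family.
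\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The ground field is $\C$ unless another one is specified.

A log Calabi--Yau fibration $f:(X,\Delta)\rightarrow Z$ is studied through the canonical bundle formula
$$K_X+\Delta\sim_{\Q}f^*(K_Z+B_Z+\M_Z),$$
in which the $\mathbf{b}$-divisor $\M$ records the variation of the fibers. Prokhorov and Shokurov conjectured that a multiple of $\M$, depending only on the dimension and on the horizontal coefficients of $\Delta$, is base point free on a birational model of $Z$ \cite[Conjecture 7.13]{PS09}. The model case is an elliptic fibration, where $12\M$ is pulled back from the $j$-line.

The conjecture is known for curve fibers \cite{PS09}, and for abelian fibers and primitive symplectic fibers with given second Betti number \cite{Fuj03,EFG25}. A weaker variant was proposed in \cite{Li24}. For arbitrary fibers, Bakker, Filipazzi, Mauri and Tsimerman proved that some multiple of $\M$ is free \cite{BFMT25}, and the denominators of $\M$ have since been bounded \cite{Ope26b,HLS26}. These two statements do not formally bound the free multiple, even over a bounded base; see Remark \ref{zariski}.

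Jiao \cite{Jia22} proved birational boundedness of log Calabi--Yau fibrations of fixed Iitaka volume, and of fibered Calabi--Yau varieties, when the general fiber has a polarization of fixed volume. His results were strengthened in \cite{JJZ25,Zhu26}. The polarization provides a single moduli space that receives all the fibrations, and $\M$ is pulled back from it. No such space is known for unpolarized Calabi--Yau fibers of dimension at least three. We prove the conjecture in both of Jiao's settings with the polarization removed.

We call the ample model of $\M$ the \emph{period model} of $f$.

\begin{defn}\label{def G}
Fix a positive integer $d$, a DCC set $\Ci\subset[0,1]\cap\Q$ and a number $v>0$. Denote by $\Cg_{lc}(d,\Ci,\leq v)$ the set of contractions $f:(X,\Delta)\rightarrow Z$ such that
\begin{itemize}
\item $(X,\Delta)$ is a projective lc pair of dimension $d$,
\item the coefficients of $\Delta$ belong to $\Ci$,
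\item $K_X+\Delta\sim_{\Q}f^*H$ for a big $\Q$-Cartier $\Q$-divisor $H$ on $Z$, and
\item $\vol(H)\leq v$.
\end{itemize}
\end{defn}

\begin{thm}\label{main 1}
There is a positive integer $m=m(d,\Ci,v)$ such that $m\M$ is $\mathbf{b}$-free for every member of $\Cg_{lc}(d,\Ci,\leq v)$. The period models of these fibrations form a bounded family.
\end{thm}

By a Calabi--Yau variety we mean a simply connected smooth projective variety $X$ with $K_X\sim 0$ and $h^i(\Co_X)=0$ for $0<i<\dim X$. For these, the constant depends on the dimension alone.

\begin{thm}\label{main 2}
Fix a positive integer $d$ and a DCC set $\Ci\subset[0,1]\cap\Q$. Consider the contractions $f:(X,\Delta)\rightarrow Z$ such that
\begin{itemize}
\item $(X,\Delta)$ is a projective klt pair of dimension $d$ with coefficients in $\Ci$,
\item $K_X+\Delta\sim_{\Q}0$, and
\item $Z$ is rationally connected.
\end{itemize}
There is $m=m(d,\Ci)$ such that $m\M$ is $\mathbf{b}$-free for all of them, and their period models form a bounded family. In particular, this holds with $m=m(d)$ for every fibration of a $d$-dimensional Calabi--Yau variety.
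\end{thm}

Both theorems follow from Theorem \ref{general}, which has two further consequences.

\begin{cor}\label{cor 1}
Fix $d,\Ci,v$ as above. Let $f:(X,\Delta)\rightarrow Z$ be an lc-trivial fibration with $\dim X=d$, $\dim Z=n>0$ and coefficients in $\Ci$. Suppose that a very ample divisor $A$ on $Z$ satisfies $A^n\leq v$ and $\M_Z\cdot A^{n-1}\leq v$. Then $m\M$ is $\mathbf{b}$-free for some $m=m(d,\Ci,v)$.
\end{cor}

\begin{cor}\label{cor 2}
In Theorem \ref{main 1}, Theorem \ref{main 2} and Corollary \ref{cor 1}, take $m\geq 2$. Then there is a reduced divisor $D$ on $Z$, with no component in common with $B_Z$, such that
\begin{itemize}
\item $(Z,B_Z+\frac1mD)$ is lc, and is klt if $(X,\Delta)$ is klt, and
\item $m\big(K_X+\Delta-f^*(K_Z+B_Z+\frac1mD)\big)$ is a principal divisor.
\end{itemize}
\end{cor}

The proof has two parts. First we show that a bounded multiple of $\M$ is pulled back from an ample \emph{line bundle} on the period model (Theorem \ref{descent}). For this we compare pluricanonical forms on different fibers through their residues on minimal lc centers. The method goes back to Fujino \cite{Fuj00} and Koll\'ar \cite{Kol16}, and these centers also play a central role in \cite{BFMT25}.

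Second we show that, in any bounded family, line bundles pulled back from ample line bundles have a common free power (Theorem \ref{uniform}). This requires no control of singularities, which matters because we have none on the period model. The statement is related to Matsusaka's theorem for singular varieties \cite{Kol85}. Its proof follows the outline of Keel's semiampleness argument \cite{Kee99}, with a bound on torsion in cohomology in place of Frobenius. Birkar's descent theorem for nef divisors \cite{Bir21} connects the two parts.

We do not prove the full conjecture of Prokhorov and Shokurov, which predicts that $m$ in Theorem \ref{main 1} is independent of $v$. Nor do we bound the total spaces. Among the results that we quote, Theorem \ref{index} comes from very recent preprints.

\section{Preliminaries}

\subsection{Conventions}
Our terminology for pairs follows \cite{Kol13}, for families \cite{Kol23}, and for generalized pairs \cite{Bir21}. The relation $r(K_X+\Delta)\sim0$ includes the assertion that $r\Delta$ is integral. For a line bundle $M$ and a coherent sheaf $F$ on a projective scheme $W$, put
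$$H^i_*(F)=\bigoplus_{m\geq0}H^i(W,F\otimes M^m),\qquad R(W)=H^0_*(\Co_W).$$
When $M$ is semiample, $R(W)$ is a finitely generated algebra and each $H^i_*(F)$ is a finite $R(W)$-module.

\subsection{$\mathbf{b}$-divisors}
A $\mathbf{b}$-divisor \emph{descends} to a model if its trace on every higher model is the pullback of its trace there. It is \emph{$\mathbf{b}$-free} (resp. \emph{$\mathbf{b}$-semiample}) if it descends to a projective model on which its trace is a base point free Cartier divisor (resp. is semiample).

\subsection{The canonical bundle formula}
In this paper an \emph{lc-trivial fibration} is a contraction $f:(X,\Delta)\rightarrow Z$ from a projective lc pair with $K_X+\Delta\sim_{\Q,Z}0$.

Suppose that $r(K_{X_\eta}+\Delta_\eta)\sim0$ on the generic fiber. Choose a generator $\phi$ of $H^0(X_\eta,r(K_{X_\eta}+\Delta_\eta))$, viewed as a relative rational $r$-canonical form. Let $f':X'\rightarrow Z'$ be a model of $f$ with $X'$ and $Z'$ smooth, and let $\Delta'$ be the crepant pullback of $\Delta$. The coefficient of a prime divisor $P$ in $B_{Z'}$ is one minus the lc threshold of $f'^*P$ over the generic point of $P$. The moduli part is determined by
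\begin{equation}\label{cbf}
\ddiv(\phi)+r\Delta'=rf'^*(B_{Z'}+\M_{Z'}).
\end{equation}
Thus $r(K_X+\Delta-f^*(K_Z+B_Z+\M_Z))$ is principal. A different $\phi$ changes $r\M$ by a principal $\mathbf{b}$-divisor.

The $\mathbf{b}$-divisor $\M$ depends only on the generic fiber and $\phi$, and commutes with generically finite base change. The generalized pair $(Z,B_Z+\M)$ is generalized lc, and is generalized klt if $(X,\Delta)$ is klt. See \cite{Amb05,Kol07}.

\begin{thm}[\cite{BFMT25}]\label{bfmt}
The moduli part of an lc-trivial fibration is $\mathbf{b}$-semiample.
\end{thm}

If $\M$ descends to $Z'$, then $\M_{Z'}$ therefore defines a contraction $h:Z'\rightarrow Y$. The normal projective variety $Y$ is the period model of $f$.

\subsection{Boundedness results}

\begin{thm}[\cite{Ope26a,HLS26}]\label{index}
Given $d$ and a DCC set $\Ci\subset[0,1]\cap\Q$, there is a positive integer $r$ with the following property. If $(V,D)$ is a connected projective slc pair of dimension at most $d$, with coefficients in $\Ci$ and $K_V+D\equiv0$, then $r(K_V+D)\sim0$.
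\end{thm}

Here numerical triviality is equivalent to $\Q$-linear triviality by \cite{Gon13}, and the case of a DCC set reduces to that of a finite set by \cite[Theorem 1.5]{HMX14}.

\begin{thm}[{\cite[Theorem 1.5]{Bir21}}]\label{birkar}
Fix positive integers $n,p$, a DCC set $\Ci$ and $v>0$. There is a number $v'$ with the following property. Let $(Z,B+\frac1p\mathbf{N}_1+\mathbf{N}_2)$ be a projective generalized lc pair of dimension $n$ such that
\begin{itemize}
\item the coefficients of $B$ lie in $\Ci$,
\item each $\mathbf{N}_j$ descends to a nef Cartier divisor on some model, and
\item the generalized log canonical divisor is big, of volume at most $v$.
\end{itemize}
Then $\mathbf{N}_1$ and $\mathbf{N}_2$ descend to a smooth projective birational model $\bar Z$ of $Z$. This model has a very ample divisor $A$ such that $A^n\leq v'$ and $A-\frac1p\mathbf{N}_{1,\bar Z}-\mathbf{N}_{2,\bar Z}$ is pseudo-effective.
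\end{thm}

\section{Log Calabi--Yau pairs}

We describe a log Calabi--Yau pair by a pluricanonical form. All weights are even, so that iterated residues involve no signs.

\begin{defn}
An \emph{lc form} of weight $p$ is a pair $(V,\phi)$, taken up to birational equivalence, with the following properties: $\phi$ is a nonzero rational $p$-canonical form on the variety $V$, and on some normal projective model $D=-\frac1p\ddiv(\phi)$ is effective and $(V,D)$ is lc. It is a \emph{klt form} if this pair is klt.
\end{defn}

Birational equivalences are required to preserve $\phi$ itself, not only $D$. An lc place $E$ of $(V,D)$ appears on some dlt modification, so $(E,\Res_E\phi)$ is an lc form by adjunction. The next lemma restates Koll\'ar's uniqueness of sources.

\begin{lem}\label{source}
There is a unique way to attach a klt form $\src(V,\phi)$ to every lc form so that
\begin{itemize}
\item $\src(V,\phi)=(V,\phi)$ if $(V,\phi)$ is klt, and
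\item $\src(V,\phi)=\src(E,\Res_E\phi)$ for every lc place $E$.
\end{itemize}
\end{lem}

\begin{proof}
By induction on the dimension, it is enough to show that two lc places $E,E'$ give the same answer. Take a dlt modification on which both appear. Then $\src(E,\Res_E\phi)$ is the residue of $\phi$ on a minimal lc center contained in $E$, and similarly for $E'$. Any two minimal lc centers of a dlt log Calabi--Yau pair are related by a birational map that matches their residues in even weight; see \cite[Proposition 14]{Kol16} and \cite[Theorem 4.45]{Kol13}.
\end{proof}

Now let $(V,D)$ be a connected projective slc pair, and let $\phi$ generate $\omega_V^{[p]}(pD)$. Each component of $V$ carries an lc form. Two components that meet along a divisor have the same residue there, and $V$ is connected in codimension one. So all components have the same source, which we again denote by $\src(V,\phi)$.

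The following lemma rests on the familiar link between indices of slc pairs and pluricanonical representations; compare \cite{Fuj00,Gon13}.

\begin{lem}\label{rigid}
Given $d$ and an even integer $r>0$, there is a positive multiple $p$ of $r$ with the following property. Let $(V,D)$ be a connected projective slc pair of dimension at most $d$ with $r(K_V+D)\sim0$, and let $\phi$ generate $\omega_V^{[p]}(pD)$. If $c\in\C^*$ and $\src(V,c\phi)=\src(V,\phi)$, then $c=1$.
\end{lem}

\begin{proof}
Let $p$ be a multiple of $r$ for which Theorem \ref{index} holds in dimension $d+1$, with coefficients in $\frac1r\mathbb{Z}\cap[0,1]$. The source of $(V,\phi)$ is a form $\psi$ on a klt pair $(S,D_S)$ with $r(K_S+D_S)\sim0$. We must show that every crepant birational self-map $g$ of $(S,D_S)$ fixes $\psi$. We may assume that $\dim S>0$ and that $(S,D_S)$ is $\Q$-factorial and terminal. Then $g$ is an isomorphism in codimension one.

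\medskip
\textit{Step 1.} We construct a polarized variety that contains the domain and the target of $g$ as disjoint divisors.

Choose a very ample divisor $A$ on $S$ such that $g^*A$ and $g_*A$ are Cartier. Consider the bundles of quotients
$$P=\mathbb{P}(\Co(A)\oplus\Co(g^*A)),\qquad P'=\mathbb{P}(\Co(g_*A)\oplus\Co(A)).$$
Let $S_0,S_1\subset P$ and $S_0',S_1'\subset P'$ be the sections given by the first and second summands. The map $g$ lifts to an isomorphism in codimension one $P\dashrightarrow P'$. It identifies the tautological classes $\xi$ and takes $S_j$ to $S_j'$.

The section ring of $\xi$ is $\bigoplus_{a,b\geq0}H^0(S,aA+bg^*A)$. It is finitely generated by \cite{BCHM10}, because $A$ and $g^*A$ are big and $(S,D_S)$ is a klt log Calabi--Yau pair. Let $U$ be its Proj, with ample class $\xi_U$.

If $q:P\rightarrow S$ is the projection, then $\xi\sim q^*A+S_1$. For small rational $\epsilon>0$, the first summand in
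$$\xi\sim_{\Q}\big(\epsilon\xi+(1-\epsilon)q^*A\big)+(1-\epsilon)S_1$$
is ample. Hence the birational contraction $P\dashrightarrow U$ is an open immersion on $P\setminus S_1$. In the same way $P'\setminus S_0'$ embeds in $U$. So $U$ contains the divisors $S_0\cong S$ and $S_1'\cong S$, and $\xi_U$ restricts to $A$ on each. They are disjoint, because the sections in $H^0(S,aA)\subset H^0(P,a\xi)$, for $a>0$, vanish on $S_1'$ and have no common zero on $S_0$.

\medskip
\textit{Step 2.} We glue the two divisors and apply Theorem \ref{index}.

Let $z$ be a fiber coordinate on $P$ with zero along $S_0$ and pole along $S_1$. The form $\Psi=\psi\wedge(dz/z)^{\otimes p}$ defines an lc log Calabi--Yau pair $(U,D_U+S_0+S_1')$. Its residues on $S_0$ and $S_1'$ are $\psi$ and $(g^{-1})^*\psi$.

Glue $S_0$ to $S_1'$ by the identity of $S$, obtaining $(\bar U,\bar D)$. A multiple of $\xi_U$ descends, so $\bar U$ is projective. Along the double locus, the pair is \'etale locally $(S,D_S)\times\{xy=0\}$. It is therefore slc, with $K_{\bar U}+\bar D\equiv0$ and coefficients in $\frac1r\mathbb{Z}$. By the choice of $p$, we have $p(K_{\bar U}+\bar D)\sim0$. A generator pulls back to a nonzero multiple of $\Psi$, and its two residues agree. Hence $g^*\psi=\psi$.
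\end{proof}

Recall that a family $(V,D)\rightarrow C$ over a smooth curve is locally stable if $(V,D+V_c)$ is slc for every $c\in C$.

\begin{lem}\label{constant}
Let $(V,D)\rightarrow C$ be a projective locally stable family with connected fibers over a smooth connected projective curve. Suppose that $\phi$ is a global generator of $\omega_{V/C}^{[p]}(pD)$. Then $\src(V_c,\phi_c)$ does not depend on $c\in C$.
\end{lem}

\begin{proof}
We use induction on the relative dimension, the case of relative dimension zero being clear. Finite base changes of $C$ are harmless.

\medskip
\textit{Step 1.} We reduce to the case where $(V,D)$ is klt.

A component of the normalization of $V$, with the conductor added to the boundary, is locally stable over $C$. Its fibers are reduced, so its Stein factorization is \'etale over $C$. Each component of such a fiber is birational to a component of a fiber of $V$, with the same form. Thus we may assume that $V$ is normal. A dlt modification is again locally stable and does not change the sources of the fibers, so we may assume that $(V,D)$ is dlt.

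Suppose that $E$ is a component of $\lfloor D\rfloor$. By adjunction, $E$ with its different is locally stable over $C$, and $\Res_E\phi$ is a global generator. Let $\Gamma$ be a component of $E_c$. At the generic point of $\Gamma$, the lc pair $(V,D+V_c)$ has the two reduced branches $E$ and $V_c$, and $V_c$ is Cartier. By the classification of lc surface germs, the pair is snc there. So $\Gamma$ is an lc place of a component of $V_c$, and the two iterated residues on $\Gamma$ agree. The connected components of $E_c$ therefore have the same source as $V_c$. We conclude by applying the induction hypothesis to the Stein factorization of $E\rightarrow C$.

\medskip
\textit{Step 2.} We treat the klt case.

The discriminant and the moduli part are both trivial. By \cite[Theorem 3.3]{Amb05}, after a finite base change the family agrees with a product $(F,D_F)\times C$ over a dense open subset of $C$, where $(F,D_F)$ is klt. Write $\phi=u\phi_F$ with $u\in\C(C)^*$.

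Fix $c\in C$ with local parameter $t$, and put $a=\mathrm{ord}_c(u)$. The form $\phi_F\wedge(dt/t)^{\otimes p}$ shows that, over a neighborhood of $c$,
$$\big(V,D+(1+\tfrac ap)V_c\big)\quad\text{and}\quad\big(F\times C,\ D_F\times C+F\times\{c\}\big)$$
are crepant birational. The second pair is plt, and its only lc place is $F\times\{c\}$. If $a>0$, the first is not sub-lc. If $a<0$, it has no lc place over $c$. Hence $a=0$. Every component of $V_c$ is then an lc place, so $V_c$ is irreducible and corresponds to $F\times\{c\}$.

Since $c$ was arbitrary, $u$ is constant. Taking residues gives $\src(V_c,\phi_c)=(F,u\phi_F)$ for all $c$.
\end{proof}

\section{Descent of the moduli part}

We use the properness of the moduli of polarized log Calabi--Yau pairs in the following form. It is applied to one fibration at a time, so the volume of the auxiliary divisor $N$ plays no role.

\begin{thm}[\cite{KX20,Bir22}]\label{extend}
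Let $(X_\eta,\Delta_\eta)$ be the generic fiber of an lc-trivial fibration over $Z$, and let $N$ be an effective ample Cartier divisor on $X_\eta$ that contains no lc center. There are $\epsilon>0$ and a projective alteration $T\rightarrow Z$ such that the pullback of $(X_\eta,\Delta_\eta+\epsilon N)$ extends to a stable family
$$(X_T,\Delta_T+\epsilon N_T)\rightarrow T\qquad\text{with}\qquad K_{X_T/T}+\Delta_T\sim_{\Q,T}0.$$
Over a normal base, an isomorphism between the generic fibers of two such families extends to the families.
\end{thm}

\begin{thm}\label{descent}
Fix $d$ and a DCC set $\Ci\subset[0,1]\cap\Q$. There is $p=p(d,\Ci)$ with the following property. Let $f:(X,\Delta)\rightarrow Z$ be an lc-trivial fibration with $\dim X=d$ and coefficients in $\Ci$. Suppose that $\M$ descends to $Z'$, and let $h:Z'\rightarrow Y$ be the morphism to the period model. Then
$$p\M_{Z'}\sim h^*L$$
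for an ample Cartier divisor $L$ on $Y$.
\end{thm}

\begin{proof}
By Theorem \ref{index}, there is an even $r=r(d,\Ci)$ with $r(K_{X_\eta}+\Delta_\eta)\sim0$. We normalize $\M$ by \eqref{cbf}. Let $p$ be given by Lemma \ref{rigid}.

\medskip
\textit{Step 1.} We realize $p\M$ as an equivariant line bundle of pluricanonical forms.

Take $g:(X_T,\Delta_T)\rightarrow T$ as in Theorem \ref{extend}. By a Galois closure and an equivariant resolution, we may assume that $T$ is smooth and maps to $Z'$, that $\C(T)/\C(Z)$ is Galois, and that its group $G$ acts on $T$. The last assertion of that theorem lifts the action to $(X_T,\Delta_T)$.

The integral divisor $r(K_{X_T/T}+\Delta_T)$ is linearly equivalent to a vertical divisor. Being $\Q$-linearly trivial over $T$, this vertical divisor is the pullback of a $\Q$-divisor on $T$, which is integral because the fibers are reduced. Hence $r(K_{X_t}+\Delta_t)\sim0$ for every $t\in T$, and
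$$\omega^{[p]}_{X_T/T}(p\Delta_T)=g^*\Lambda$$
for a $G$-linearized line bundle $\Lambda$ on $T$. A nonzero vector $\tau\in\Lambda_t$ is a generator of $\omega_{X_t}^{[p]}(p\Delta_t)$.

The discriminant of $g$ is zero. So the divisor of the invariant rational section $\phi^{p/r}$ of $\Lambda$ is the pullback of $p\M_{Z'}$. Write $\pi:T\rightarrow Y$ for the induced morphism. For some $k>0$ and some ample line bundle $H$ on $Y$, there is a $G$-equivariant isomorphism $\Lambda^k\cong\pi^*H$. We also have $(\pi_*\Co_T)^G=\Co_Y$, so $G$ is transitive on the connected components of each fiber of $\pi$.

\medskip
\textit{Step 2.} We find an invariant $k$-th root of a generator of $H$ along each fiber of $\pi$.

Fix $y\in Y$ and a generator $\sigma$ of $H$ near $y$. Over a neighborhood of $\Phi=\pi^{-1}(y)_{\mathrm{red}}$, consider the finite \'etale cover
$$P=\{\tau\in\Lambda:\ \tau^k=\pi^*\sigma\}.$$
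To a point $\tau\in P|_\Phi$ over $t$, attach the klt form $\src(X_t,\tau)$. This assignment is $G$-invariant.

Let $C$ be the normalization of an irreducible curve in the projective scheme $P|_\Phi$. The pullback of $\Lambda$ to $C$ has a tautological generator, so the assignment is constant on $C$ by Lemma \ref{constant}. It is therefore constant on each connected component of $P|_\Phi$.

Let $\Sigma\subset P|_\Phi$ be a nonempty level set. It is open, closed and $G$-stable. So is its image in $\Phi$, which must therefore be all of $\Phi$. By Lemma \ref{rigid}, $\Sigma$ has at most one point over each $t\in\Phi$. Thus $\Sigma$ is a $G$-invariant section of $P|_\Phi\rightarrow\Phi$.

\medskip
\textit{Step 3.} We descend $\Lambda$.

Let $Y^h$ be the henselization of $Y$ at $y$. By proper base change for finite \'etale covers, $\Sigma$ extends uniquely to a section of $P$ over $T\times_YY^h$. The extension is a generator of $\Lambda$, and it is $G$-invariant by uniqueness.

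Since $y$ was arbitrary and $(\pi_*\Co_T)^G=\Co_Y$, the sheaf $L=(\pi_*\Lambda)^G$ is a line bundle with $\pi^*L\cong\Lambda$ equivariantly. It is ample because $L^k\cong H$. Finally, the quotient of $\phi^{p/r}$ by a rational section of $L$ lies in $\C(T)^G=\C(Z)$. Hence $p\M_{Z'}\sim h^*L$.
\end{proof}

\section{Uniform base point freeness}

\begin{defn}
A line bundle on a projective scheme is \emph{of ample origin} if it is the pullback of an ample line bundle under a morphism to a projective scheme.
\end{defn}

\begin{thm}\label{uniform}
Let $\mathcal{W}\rightarrow T$ be a projective morphism of schemes of finite type, and let $\mathcal{M}$ be a line bundle on $\mathcal{W}$. Let $\Theta$ be the set of closed points $t$ for which $\mathcal{M}_t$ is of ample origin. Then $\Theta$ is covered by finitely many locally closed subvarieties of $T$, over each of which $\mathcal{M}$ is relatively semiample. In particular, there is $m>0$ such that $\mathcal{M}_t^m$ is globally generated for all $t\in\Theta$.
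\end{thm}

\begin{rem}\label{zariski}
The statement fails for bundles that are merely semiample. Following Zariski, blow up twelve points on a smooth plane cubic, and let $M=4H-\sum E_i$. If the restriction of $M$ to the cubic has finite order $N$, then $M$ is semiample, but $mM$ can be free only when $N$ divides $m$. All these pairs lie in one bounded family. This is why we need Theorem \ref{descent} rather than a bound on the denominators of $\M$.
\end{rem}

By Noetherian induction on the closure of $\Theta$, we may assume that $T$ is integral and $\Theta$ is dense. It then suffices to prove semiampleness on the geometric generic fiber. Let $K$ be an algebraic closure of $\C(T)$.

Any projective $K$-scheme $W$ with a line bundle $M$ spreads out over a variety $T'$ that is dominant and generically finite over $T$. Call a closed point of $T'$ \emph{good} if it lies over $\Theta$. Call $(W,M)$ \emph{good} if, for some spreading out, $M_t$ is of ample origin at every good point $t$. We then write $M_t=\pi_t^*L_t$, with $\pi_t:W_t\rightarrow Y_t$ surjective and $L_t$ ample.

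We will shrink $T'$ and pass to generically finite covers without comment. The good points remain dense. Goodness is preserved by pullback along morphisms of projective $K$-schemes, and we write $M$ for all such pullbacks. Generic base change gives the following principle:
\begin{itemize}
\item[$(*)$] if, for a fixed $m$, the bundle $M_t^m$ is globally generated at all good points, then $M^m$ is globally generated.
\end{itemize}

Theorem \ref{uniform} follows from the next proposition. The induction requires us to allow reducible and nonreduced schemes.

\begin{prop}
If $(W,M)$ is good, then $M$ is semiample.
\end{prop}

\begin{proof}
The bundle $M$ is nef. For an integral closed subscheme $V\subset W$, the numerical dimension of $M|_V$ equals $\dim\pi_t(V_t)$ at general good points. We use induction on the maximum $k$ of these numbers. If $k=0$, then $M_t$ is trivial and $(*)$ applies.

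Suppose that $k\geq1$. Call an integral subscheme \emph{large} if $M$ has numerical dimension $k$ on it. Call a closed subset \emph{small} if it contains no large subscheme. By induction, $M$ is semiample on every subscheme with small support.

\medskip
\textit{Step 1.} We prove that $M$ is semiample on every large $V$ of dimension $k$.

Here $M|_V$ is big, so $M^a|_V\cong A\otimes\Co_V(E)$ for some $a>0$, an ample $A$ and an effective Cartier divisor $E$. By Fujita vanishing, there is $b>0$ such that $H^1(V,A^b\otimes M^m)=0$ for all $m\geq0$. Hence all sections of $M^{ab+m}$ on the scheme $bE$ lift to $V$. The stable base locus of $M|_V$ lies in $E$, and $M|_{bE}$ is semiample because $E$ is small. So the stable base locus is empty.

\medskip
\textit{Step 2.} We establish a criterion for semiampleness.

Let $W'\rightarrow W$ be finite and surjective, with $M$ semiample on $W'$. Put $S=R(W')$. Call a homogeneous prime $\mathfrak p\subset S$ a \emph{top prime} if $\dim S/\mathfrak p=k+1$. Top primes are minimal. Call a homogeneous element of positive degree \emph{admissible} if it lies in no top prime, or equivalently if its zero locus is small. We claim that $M$ is semiample on $W$ provided that
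\begin{equation}\label{conductor}
\tau S\subset\mathrm{Im}\big(R(W)\rightarrow S\big)\quad\text{for some admissible }\tau\in S.
\end{equation}

Let $\Sigma$ be the multiplicatively closed set of homogeneous elements of $R(W)$ with admissible image. Prime avoidance, followed by multiplication by $\tau$, shows:
\begin{itemize}
\item[(a)] A homogeneous ideal of $S$ that lies in no top prime contains the image of an element of $\Sigma$.
\end{itemize}
In particular, every coherent sheaf on $W$ with small support is killed by an element of $\Sigma$.

Say that a graded $R(W)$-module is \emph{negligible} if a single element of $\Sigma$ kills it. Let $\mathfrak p$ be a top prime. A nonzero graded $R(W)$-submodule of $S/\mathfrak p$ contains $\tau u\cdot S/\mathfrak p$ for some homogeneous $u\notin\mathfrak p$. Applying (a) to the ideal $\mathfrak p+(\tau u)$ gives:
\begin{itemize}
\item[(b)] The quotient of $S/\mathfrak p$ by a nonzero graded $R(W)$-submodule is negligible.
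\end{itemize}

Let $\mathcal N$ be the class of graded $R(W)$-modules with a finite filtration in which each factor is either negligible or, up to shift, a submodule of $S/\mathfrak p$ for a top prime $\mathfrak p$. By (b), this class is closed under submodules, quotients and extensions. By (a) and prime filtrations, it contains every finite graded $S$-module. Elements of $\Sigma$ act injectively on $S/\mathfrak p$ for each top prime, so:
\begin{itemize}
\item[(c)] The $\Sigma$-torsion submodule of a member of $\mathcal N$ is negligible.
\end{itemize}

Next we show that $H^i_*(F)\in\mathcal N$ for all $i$ and every coherent sheaf $F$ on $W$. This property of $F$ passes to direct summands, and from any two terms of a short exact sequence to the third. We use induction on the dimension of the support. After filtering $F$, we may assume that it is a sheaf of generic rank $\rho>0$ on an integral subscheme $V$. Choose an integral subscheme $V'\subset W'$ mapping onto $V$, say with degree $e$, and let $F'$ be the direct image of $\Co_{V'}$. Each $H^i_*(F')$ is a finite $S$-module, so $F'$ has the property. The sheaves $F^{\oplus e}$ and $F'^{\oplus\rho}$ are generically isomorphic. The graph of a generic isomorphism extends to a coherent sheaf that maps to both, with kernels and cokernels of smaller support. Hence $F^{\oplus e}$ has the property, and so does $F$.

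We can now prove the claim. Let $J\subset\Co_W$ be the largest coherent subsheaf with small support, and put $F=\Co_W/J$. Elements of $\Sigma$ act injectively on $F$. By (a) and (c), some $s\in\Sigma$ kills both $J$ and the $\Sigma$-torsion of $H^1_*(F)$. Let $a$ be its degree. For $j=1,2$, the zero scheme $D_j$ of $s^j$ has ideal sheaf isomorphic to $F\otimes M^{-ja}$. The inclusion between the two ideals is multiplication by $s$.

Take $m\geq2a$ and $u\in H^0(D_2,M^m)$. The obstruction to lifting $u$ to $W$ is a class
$$o\in H^1(W,F\otimes M^{m-2a}).$$
It maps to zero in $H^1(W,M^m)$, so $s^2o=0$ in $H^1_*(F)$. By the choice of $s$, we get $so=0$. But $so$ is the obstruction to lifting $u|_{D_1}$, so $u|_{D_1}$ lifts to $W$. Since $D_2$ is small, such sections generate $M^m$ along $D_1$ for sufficiently divisible $m$. A power of $s$ generates it elsewhere. This proves the claim.

\medskip
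\textit{Step 3.} We verify \eqref{conductor}, with $W'$ reduced, when $W$ is reduced.

Let $\nu:\widetilde W\rightarrow W$ be the normalization, and put $Q=\nu_*\Co_{\widetilde W}/\Co_W$. Let $Q_0\subset Q$ be the largest coherent subsheaf with small support. Its preimage $\mathcal A\subset\nu_*\Co_{\widetilde W}$ consists of the sections that are regular on $W$ away from the support of $Q_0$, so it is a subalgebra. Define $W'=\mathrm{Spec}_W\mathcal A$.

We first show that $M$ is semiample on $W'$. The normalizations of the small components of $W$ are connected components of $W'$, and the induction hypothesis applies to them. Let $W''$ be the rest of $W'$.

In each large component of $W$, choose a large subvariety $V_j$ of dimension $k$, for example by cutting with general hyperplanes. By Step 1, a fixed power $M^{m_0}$ is globally generated on all $V_j$, and hence on all $V_{j,t}$. Put $e_0=\max_j(M^k\cdot V_j)$.

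Let $t$ be a good point. We may take $Y_t$ reduced. Let $Y'$ be the normalization of a $k$-dimensional component of $Y_t$. The normalization of some $V_{j,t}$ maps onto $Y'$ with finite degree $e$. Since $L_t$ is an ample line bundle, $e\leq e_0$. Let $Y''\rightarrow Y'$ be the finite part of the Stein factorization of this map. The pullback of $L_t^{m_0}$ to $Y''$ is globally generated. Given $y\in Y'$, choose a section that vanishes at no point over $y$. Its norm is a section of $L_t^{m_0e}$ on $Y'$ that does not vanish at $y$. So $L_t^m$ is globally generated on $Y'$ for $m=m_0\cdot e_0!$, a number independent of $t$.

Pull these sections back to the components of $\widetilde W_t$ that dominate $Y'$, and extend them by zero. They are regular on $W_t$ outside the preimage of a subset of $Y_t$ of dimension less than $k$. Their images in $Q_t\otimes M_t^m$ thus have small support. All associated subvarieties of $Q/Q_0$ are large, and after shrinking $T'$ the same holds for $(Q/Q_0)_t$. So these sections lie in $\mathcal A_t\otimes M_t^m$. As $Y'$ varies, they generate $M_t^m$ on $W''_t$. By $(*)$, $M$ is semiample on $W''$.

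The annihilator $\mathfrak c$ of $Q_0=\mathcal A/\Co_W$ is an ideal of $\mathcal A$ contained in $\Co_W$, and its zero locus is small. By prime avoidance in $S=R(W')$, some admissible element vanishes on this locus. A power $\tau$ of it is a section of $\mathfrak c\otimes M^{\deg\tau}$. Then $\tau S\subset R(W)$, which is \eqref{conductor}.

\medskip
\textit{Step 4.} We treat an arbitrary $W$.

Let $W_j\subset W$ be defined by the $j$-th power of the nilradical, so that $W_1=W_{\mathrm{red}}$. Construct $W'$ and $S$ for $W_1$ as in Step 3. We prove \eqref{conductor} for $W_j$ by induction on $j$.

Assume that it holds for $W_j$, with the element $\tau_j$. By Step 2, $M$ is semiample on $W_j$. So $R=R(W_j)$ is finitely generated, of dimension $k+1$. Let $I$ be the ideal of $W_j$ in $W_{j+1}$, which is an $\Co_{W_1}$-module. Then $N=H^1_*(I)$ is a finite $R$-module, killed by the nilradical $\mathfrak n$ of $R$.

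The connecting map $\delta:R\rightarrow N$ is a derivation, and its kernel is the image of $R(W_{j+1})$. Since $\mathfrak nN=0$, the subspace $\delta(\mathfrak n)$ is an $R$-submodule. We obtain a derivation
$$\bar\delta:R/\mathfrak n\rightarrow N/\delta(\mathfrak n).$$
Let $N'$ be the submodule generated by its image. We claim that $\dim N'\leq k$.

The graded algebra $R$ and all the modules $H^i_*(\Co_{W_j})$ and $H^i_*(I)$ are finitely generated. By generic freeness and base change, we may shrink $T'$ so that $R$, $\mathfrak n$, $N$, $\delta$ and $N'$ specialize, in all degrees at once, to the corresponding objects of each fiber. At a good point, $M_t$ is semiample on $W_{j+1,t}$, so $R_t$ is finite over $\ker\delta_t$. The residue field of $R_t$ at any minimal prime is therefore algebraic over the field generated by $\ker\delta_t$. In characteristic zero, this forces $\bar\delta_t$ to vanish there. Hence $\dim N'_t\leq k$, and the claim follows.

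So $N'$ is killed by a homogeneous element $\theta\in R$ of positive degree that lies in no prime of dimension $k+1$. Its image in $S$ is admissible. For every $u\in R$ we have
$$\bar\delta(\theta^2u)=2\theta u\,\bar\delta(\theta)+\theta^2\,\bar\delta(u)=0,$$
so $\theta^2R\subset\ker\delta+\mathfrak n$. The ideal $\mathfrak n$ maps to zero in the reduced ring $S$. Thus \eqref{conductor} holds for $W_{j+1}$ with the element $\theta^2\tau_j$. Since $W_j=W$ for large $j$, Step 2 completes the proof.
\end{proof}

\section{Boundedness of period models}

\begin{defn}
Fix a positive integer $d$, a DCC set $\Ci\subset[0,1]\cap\Q$ and $v>0$. Denote by $\Cp(d,\Ci,v)$ the set of lc-trivial fibrations $f:(X,\Delta)\rightarrow Z$, with $\dim X=d$ and coefficients in $\Ci$, for which there exist
\begin{itemize}
\item a normal projective variety $Z_1$ birational to $Z$,
\item a boundary $B_1$ with coefficients in $\Ci$ such that $(Z_1,B_1+\M)$ is generalized lc, and
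\item a nef Cartier divisor $H_1$ on $Z_1$ with
$$0<\vol(K_{Z_1}+B_1+\M_{Z_1}+H_1)\leq v.$$
\end{itemize}
\end{defn}

\begin{thm}\label{general}
There is a positive integer $m=m(d,\Ci,v)$ such that $m\M$ is $\mathbf{b}$-free for every member of $\Cp(d,\Ci,v)$.

Moreover, there are projective morphisms $\mathcal Z\rightarrow\mathcal Y\rightarrow T$, with $T$ of finite type, that have the following property. For each member there is a closed point $t\in T$ such that $\mathcal Z_t$ is a smooth birational model of $Z$, the moduli part descends to $\mathcal Z_t$, and $\mathcal Z_t\rightarrow\mathcal Y_t$ is the morphism to the period model.
\end{thm}

\begin{proof}
Let $p$, $Y$ and $L$ be as in Theorem \ref{descent}, and put $n=\dim Z$. We may assume that $n>0$.

\medskip
\textit{Step 1.} We place the line bundle defined by $p\M$ in a bounded family.

Apply Theorem \ref{birkar} to $(Z_1,B_1)$, with $\mathbf N_1=p\M$ and with $\mathbf N_2$ defined by $H_1$. We obtain a smooth model $\bar Z$ to which $\M$ descends, and a very ample divisor $A$ on it with $A^n\leq v'$. The divisor $N=p\M_{\bar Z}$ is nef and Cartier, and $N\cdot A^{n-1}\leq pv'$.

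By Kodaira vanishing and Castelnuovo--Mumford regularity, both $K_{\bar Z}+(n+2)A$ and $K_{\bar Z}+(n+2)A+N$ are very ample. Their degrees with respect to $A$ are bounded. So $N$ is linearly equivalent to a difference of effective divisors of bounded degree. Hence all the pairs $(\bar Z,\Co(N))$ occur as fibers of one projective family $(\mathcal W,\mathcal M)\rightarrow T$ of finite type.

\medskip
\textit{Step 2.} We apply Theorem \ref{uniform}.

On a resolution of $\bar Z\dashrightarrow Y$, the pullbacks of $N$ and $L$ are linearly equivalent. So $N$ is semiample, $\bar Z\dashrightarrow Y$ is a morphism, and $\Co(N)$ is the pullback of $\Co(L)$. Thus $\Co(N)$ is of ample origin, and Theorem \ref{uniform} shows that a fixed multiple of $N$ is free.

Replace $T$ by the disjoint union of the subvarieties given by that theorem, and let $\mathcal Z$ be the restricted family. Take $\mathcal Y$ to be the relative ample model of $\mathcal M$. After a further stratification, its formation commutes with restriction to fibers. This gives the second assertion.
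\end{proof}

\section{Proof of Theorem \ref{main 1}}

\begin{proof}[Proof of Theorem \ref{main 1}]
By the ACC for lc thresholds \cite[Theorem 1.1]{HMX14}, the coefficients of $B_Z$ lie in a DCC set $\Ci'\subset[0,1]\cap\Q$ that depends only on $d$ and $\Ci$. The generalized pair $(Z,B_Z+\M)$ is generalized lc, and $K_Z+B_Z+\M_Z\sim_{\Q}H$. Taking $Z_1=Z$, $B_1=B_Z$ and $H_1=0$, we see that $f\in\Cp(d,\Ci\cup\Ci',v)$. Now apply Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor 1}]
Let $Z_1\rightarrow Z$ be a resolution to which $\M$ descends, and let $A_1$ be the pullback of $A$. Put $B_1=0$ and $H_1=(n+2)A_1$. Then $D=K_{Z_1}+\M_{Z_1}+H_1$ is big.

A general curve section of $(Z,A)$ has degree at most $v$, hence bounded genus. By adjunction and the bound on $\M_Z\cdot A^{n-1}$, the number $D\cdot A_1^{n-1}$ is bounded. The Khovanskii--Teissier inequality, applied to Fujita approximations of $D$, gives
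$$\vol(D)\leq\frac{(D\cdot A_1^{n-1})^n}{(A_1^n)^{n-1}}.$$
So Theorem \ref{general} applies.
\end{proof}

\section{Rationally connected bases}

\begin{thm}[{\cite[Theorem 1.7]{Bir23}}]\label{rc}
Fix $n$ and $\epsilon>0$. Consider the rationally connected projective varieties $Z$ of dimension $n$ that carry a generalized $\epsilon$-lc pair $(Z,B+\mathbf N)$ with $K_Z+B+\mathbf N_Z\sim_{\Q}0$. They are bounded up to isomorphism in codimension one.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main 2}]
Let $p$ be as in Theorem \ref{descent}. By Theorem \ref{index}, we may replace it by a bounded multiple so that $p(K_X+\Delta)\sim0$. Then \eqref{cbf} shows that $pf^*(K_Z+B_Z+\M_Z)$ is the divisor of a rational function. This function has no horizontal zeros or poles, so it belongs to $\C(Z)$. Thus $p(K_Z+B_Z+\M_Z)$ is principal.

Since $p\M$ is integral, $pB_{Z'}$ is then integral on every model $Z'$. All coefficients of $B_{Z'}$ are less than one, so $(Z,B_Z+\M)$ is generalized $\frac1p$-lc.

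By Theorem \ref{rc}, $Z$ is isomorphic in codimension one to a normal variety $Z_1$ with a very ample divisor $H_1$ of bounded volume. Let $B_1$ be the transform of $B_Z$. Its coefficients lie in $\frac1p\mathbb Z$. The generalized pair $(Z_1,B_1+\M)$ is crepant to $(Z,B_Z+\M)$, and
$$\vol(K_{Z_1}+B_1+\M_{Z_1}+H_1)=\vol(H_1).$$
Theorem \ref{general} now gives both conclusions. For the last sentence of the theorem, the base of a fibration of a Calabi--Yau variety is rationally connected by \cite[Corollary 5.1]{BDCS20}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor 2}]
By construction, $m$ is a multiple of the integer $r$ in \eqref{cbf}. Choose a log resolution $Z'\rightarrow Z$ to which $\M$ descends, so that $m\M_{Z'}$ is free. A general member $D'\in|m\M_{Z'}|$ is smooth and meets the support of $B_{Z'}$ transversally. Thus $(Z',B_{Z'}+\frac1mD')$ is sub-lc, and it is sub-klt if $(X,\Delta)$ is klt. The pushforward $D$ of $D'$ has the required properties.
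\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[Amb05]{Amb05} F. Ambro, \textit{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem[BFMT25]{BFMT25} B. Bakker, S. Filipazzi, M. Mauri, and J. Tsimerman, \textit{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, arXiv:2508.19215.

\bibitem[Bir21]{Bir21} C. Birkar, \textit{Boundedness and volume of generalised pairs}, arXiv:2103.14935.

\bibitem[Bir22]{Bir22} C. Birkar, \textit{Moduli of algebraic varieties}, arXiv:2211.11237.

\bibitem[Bir23]{Bir23} C. Birkar, \textit{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

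\bibitem[BDCS20]{BDCS20} C. Birkar, G. Di Cerbo, and R. Svaldi, \textit{Boundedness of elliptic Calabi--Yau varieties with a rational section}, arXiv:2010.09769v1.

\bibitem[EFG+25]{EFG25} P. Engel, S. Filipazzi, F. Greer, M. Mauri, and R. Svaldi, \textit{Boundedness of some fibered $K$-trivial varieties}, arXiv:2507.00973.

\bibitem[Fuj00]{Fuj00} O. Fujino, \textit{Abundance theorem for semi log canonical threefolds}, Duke Math. J. \textbf{102} (2000), 513--532.

\bibitem[Fuj03]{Fuj03} O. Fujino, \textit{A canonical bundle formula for certain algebraic fiber spaces and its applications}, Nagoya Math. J. \textbf{172} (2003), 129--171.

\bibitem[Gon13]{Gon13} Y. Gongyo, \textit{Abundance theorem for numerically trivial log canonical divisors of semi-log canonical pairs}, J. Algebraic Geom. \textbf{22} (2013), 549--564.

\bibitem[HMX14]{HMX14} C. D. Hacon, J. McKernan, and C. Xu, \textit{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

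\bibitem[HLS26]{HLS26} Z. Hu, K. Liu, and Y. Shen, \textit{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem[JJZ25]{JJZ25} X. Jiang, J. Jiao, and M. Zhu, \textit{Boundedness of polarized log Calabi--Yau fibrations with bounded bases}, preprint, 2025.

\bibitem[Jia22]{Jia22} J. Jiao, \textit{Boundedness of polarized log Calabi--Yau fibrations}, arXiv preprint, 2022.

\bibitem[Kee99]{Kee99} S. Keel, \textit{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999), 253--286.

\bibitem[Kol85]{Kol85} J. Koll\'ar, \textit{Toward moduli of singular varieties}, Compos. Math. \textbf{56} (1985), 369--398.

\bibitem[Kol07]{Kol07} J. Koll\'ar, \textit{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \textit{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

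\bibitem[Kol16]{Kol16} J. Koll\'ar, \textit{Sources of log canonical centers}, Adv. Stud. Pure Math. \textbf{70} (2016), 29--48.

\bibitem[Kol23]{Kol23} J. Koll\'ar, \textit{Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KX20]{KX20} J. Koll\'ar and C. Xu, \textit{Moduli of polarized Calabi--Yau pairs}, Acta Math. Sin. (Engl. Ser.) \textbf{36} (2020), 631--637.

\bibitem[Li24]{Li24} Z. Li, \textit{A variant of the effective adjunction conjecture with applications}, J. Pure Appl. Algebra \textbf{228} (2024).

\bibitem[Ope26a]{Ope26a} OpenAI, \textit{Uniform indices for semi-log-canonical log Calabi--Yau pairs}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem[Ope26b]{Ope26b} OpenAI, \textit{Uniform log Iitaka fibrations and bounded moduli denominators}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem[PS09]{PS09} Yu. G. Prokhorov and V. V. Shokurov, \textit{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009), 151--199.

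\bibitem[Zhu26]{Zhu26} H. Zhu, \textit{Boundedness of polarized log Calabi--Yau fibrations}, arXiv:2610.13178.

\end{thebibliography}
\end{document}
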